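\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\E}{\mathcal E}
\newcommand{\SG}{\mathcal S_G}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathrm T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ep}{\varepsilon}

\title[$\W$-stable actions of amenable groups]
{The classification of $\W$-stable actions of locally compact amenable groups by traces}
\author{Claude}
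\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a second countable locally compact amenable group. Freely shift-absorbing actions of $G$ on separable nuclear C*-algebras are classified, after tensoring with the Razak--Jacelon algebra $\W$ and the compact operators $\K$, by the induced actions on the cones of lower semicontinuous traces. Neither simplicity nor the UCT is assumed. We deduce that there is one action $\gamma$ of $G$ on $\W\otimes\K$ such that, for every action $\alpha$ on a separable nuclear C*-algebra, the action on the trace cone is a complete invariant for the cocycle conjugacy class of $\alpha\otimes\gamma$.
\end{abstract}

\maketitle

\section{Introduction}

Kirchberg showed that a stable $\mathcal O_2$-stable separable nuclear C*-algebra is determined by its ideal lattice (see \cite{Ga}). On the finite side, the Razak--Jacelon algebra $\W$ (\cite{Ja}) takes the place of $\mathcal O_2$, and traces take the place of ideals. The simple case is due to Elliott, Gong, Lin, and Niu (\cite{EGLN}). Robert asked whether $A\otimes\W\otimes\K$ is determined by the cone $\T(A)$ of extended lower semicontinuous traces for every separable nuclear $A$, and this has recently been confirmed in \cite{OA1}.

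Kirchberg's theorem has a dynamical form, valid for locally compact groups, due to Pagliero and Szab\'o (\cite{PS}; see also \cite{GS}). In the presence of traces less is known. Nawata proved an equivariant $\W$-absorption theorem for discrete amenable groups and simple monotracial algebras (\cite{Na1}; see also \cite{Na2}). Szab\'o classified Rokhlin flows on simple KK-contractible algebras of finite nuclear dimension (\cite{Sz2}). Gardella has classified strongly outer amenable actions on simple unital stably finite classifiable algebras (\cite{Gar}). These results leave open the dynamical form of Robert's question. To our knowledge, even the $\W$-absorption theorem was not known for general locally compact amenable groups.

We settle both problems. Throughout, $G$ is a second countable locally compact amenable group.

\begin{Theorem}[Theorem \ref{main}]
There is a trace-preserving action $\gamma$ of $G$ on $\W\otimes\K$ with the following property. If $\alpha$ and $\beta$ are any actions of $G$ on separable nuclear C*-algebras $A$ and $B$, then $\alpha\otimes\gamma$ and $\beta\otimes\gamma$ are cocycle conjugate if and only if the topological cones $\T(A)$ and $\T(B)$ are equivariantly isomorphic.
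\end{Theorem}

In particular, $\alpha\otimes\gamma$ is cocycle conjugate to $\gamma$ for every action on a simple unital separable nuclear C*-algebra with a unique tracial state.

Behind this is a classification under an intrinsic hypothesis. We call an action \emph{freely shift-absorbing} if its central sequences contain a semicircular system on which $G$ acts by infinitely many copies of the regular representation (Definition \ref{Dshift}). This is modelled on the isometric shift-absorption of Gabe and Szab\'o (\cite{GS}). Their isometries are replaced by real parts of isometries, which are compatible with traces.

\begin{Theorem}[Theorem \ref{iso}]
Let $\alpha$ and $\beta$ be actions of $G$ on separable nuclear C*-algebras $A$ and $B$ such that $\alpha\otimes\id_{\W\otimes\K}$ and $\beta\otimes\id_{\W\otimes\K}$ are freely shift-absorbing. Then every equivariant isomorphism $\T(B)\to\T(A)$ is induced by a cocycle conjugacy between these two actions.
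\end{Theorem}

This applies, for instance, to Rokhlin flows on arbitrary separable nuclear C*-algebras (Corollary \ref{flows}). We do not treat amenable actions of non-amenable groups, nor do we determine which actions on a given cone occur.

The method comes from \cite{EGLN}. For a KK-contractible algebra, stable uniqueness holds with a number of extra copies that is fixed before the target is known. In \cite{EGLN} this is used to absorb a tracially small summand (Theorem 4.3 there), and to glue maps of different multiplicities (Theorem 7.4 there). We place the unitaries given by stable uniqueness in a tensor factor on which $G$ acts trivially. They are then invariant and respect all ideals, so no equivariant or ideal-related KK-theory is needed.

Two further steps are required. Section \ref{Scomp} shows that two equivariant maps with the same traces differ only by a tracially small summand. It uses an equivariant version, for intertwiners, of the rectangular matrix argument of Haagerup and Thorbj\o rnsen (\cite{HT1}). Section \ref{Sex} constructs an equivariant map from a cone, in the spirit of \cite{SWW} and \cite{TWW}, and glues it to two rescaled copies of itself. The result is a map from the Kishimoto--Kumjian picture of $\W\otimes\K$. The case of the trivial group (\cite{OA1}) is an input, and we claim nothing new in that case.

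\section{Trace cones, sequence algebras, and free shift-absorption}

By a \emph{$G$-algebra} we mean a separable nuclear C*-algebra with a continuous action of $G$. We use left Haar measure and write $\lambda$ for the left regular representation. Put $\K_G=\K(L^2(G))$, with the action $\Ad\lambda$. The universal UHF algebra $Q$, and the algebras $\W$, $\K$, and $\E:=\W\otimes\K$, carry the trivial action unless another is named.

\begin{defn}
Denote by $\T(A)$ the cone of all lower semicontinuous traces $A_+\to[0,\infty]$, with the topology of \cite{ERS}. An action on $A$ induces an action on $\T(A)$. If $C$ is a tensor product of copies of $\W$, $Q$, $\K$, and $\K_G$, we write $\Tr$ for its canonical trace, and we identify $\T(A)$ with $\T(A\otimes C)$ by $\tau\mapsto\tau\otimes\Tr$.
\end{defn}

\begin{thm}[\cite{OA1}, \cite{OA2}]\label{OA}
Let $A$ and $B$ be separable nuclear C*-algebras.
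\begin{enumerate}
\item Every isomorphism of topological cones $\T(B)\to\T(A)$ is induced by an isomorphism $A\otimes\E\to B\otimes\E$.
\item The algebra $A\otimes\mathcal Z$, and hence $A\otimes\E$, has nuclear dimension at most one.
\end{enumerate}
\end{thm}

\begin{rem}\label{Wfacts}
The algebra $\W$ is simple, nuclear, and KK-contractible, and $\W\otimes Q\cong\W\cong\W\otimes\W$ (\cite{Ja}, \cite{EGLN}). One has $\T(\E)=\{c\Tr:c\in[0,\infty]\}$, and automorphisms of $\E$ scale the trace by every positive number.

By \cite{KK}, \cite{De}, and \cite{Ro2}, there are $\kappa_1,\kappa_2\in(0,1)$ such that
\begin{equation}\label{KKpic}
\E\cong\mathcal O_2\rtimes\R,
\end{equation}
where $t\in\R$ multiplies the $j$-th generating isometry by $\kappa_j^{it}$. Rescaling time, we assume that $\kappa_1+\kappa_2=1$. The dual flow scales the trace non-trivially (\cite{KK}).
\end{rem}

\begin{lem}\label{product}
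Let $C$ and $A$ be nuclear. Two traces $\tau,\tau'\in\T(C\otimes A)$ which agree on all $c\otimes a$, $c\in C_+$, $a\in A_+$, are equal.
\end{lem}

\begin{proof}
Let $J$ be the closed ideal generated by the positive elements of finite $\tau$-trace. By nuclearity, $J$ is generated by the positive elementary tensors it contains (2.17 of \cite{BK}). If $c\otimes a\in J$, then $(c-\ep)_+\otimes(a-\ep)_+$ lies in the Pedersen ideal of $J$ and so has finite trace. Thus $J$ is generated by the positive elementary tensors of finite trace, and $\tau'$ gives the same ideal.

Let $c\otimes a$ have finite trace. Its hereditary subalgebra has an approximate unit of elementary tensors $u_k$ of finite trace. The bounded functionals $\tau(u_k\cdot u_k)$ and $\tau'(u_k\cdot u_k)$ coincide. Hence the traces agree on this hereditary subalgebra, and so on the ideal it generates. By additivity and lower semicontinuity they agree on $J_+$. Outside $J$ both are infinite.
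\end{proof}

\begin{defn}\label{Dseq}
For an action $\beta$ on $B$, let $B_\infty\subseteq\ell^\infty(B)/c_0(B)$ be the image of the algebra of bounded sequences $(b_n)$ for which $g\mapsto(\beta_g(b_n))_n$ is norm continuous. A bounded sequence represents a fixed element of $B_\infty$ exactly when $\|\beta_g(b_n)-b_n\|\to0$ uniformly on compact sets. If $(D,\alpha)$ is a $G$-algebra, an equivariant homomorphism $\phi:D\to B_\infty$ lifts to completely positive contractions $\phi_n:D\to B$. For each $a\in D$ we then have $\|\beta_g\phi_n(a)-\phi_n\alpha_g(a)\|\to0$ uniformly on compact sets.

We use the usual \emph{diagonal argument}: countably many norm conditions which can be met simultaneously to any tolerance can be met exactly. The conditions may involve suprema over compact subsets of $G$, so they can express continuity and equivariance. Every separable C*-algebra with an action has an approximate unit which is asymptotically invariant, uniformly on compact sets (Lemma 1.4 of \cite{Ka}). So every separable subset of $B_\infty$ has a fixed positive contraction as a local unit.

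Given $\tau_n\in\T(B)$ and a free ultrafilter $\omega$, the formula
$$\tau(b)=\sup_{\ep>0}\lim_{n\to\omega}\tau_n((b_n-\ep)_+)$$
defines a lower semicontinuous trace on $\ell^\infty(B)/c_0(B)$ (Lemma 3.1 of \cite{ERS}). We call it a \emph{limit trace}. If $\tau_n$ is constant, its restriction to $B$ is that constant.
\end{defn}

\begin{defn}\label{Dshift}
Let $\ell(\zeta)$, $\zeta\in L^2(G)\otimes\ell^2$, be the creation operators on the full Fock space, and put $s(\zeta)=\ell(\zeta)+\ell(\bar\zeta)^*$. Let $\SG$ be the unital C*-algebra generated by all $s(\zeta)$, with the action $s(\zeta)\mapsto s((\lambda_g\otimes1)\zeta)$.

A $G$-algebra $B$ is \emph{freely shift-absorbing} if there is an equivariant homomorphism
$$\Theta:B\otimes\SG\to B_\infty\quad\text{with}\quad\Theta(b\otimes1)=b,\quad b\in B.$$
This property passes to tensor products with arbitrary $G$-algebras and to perturbations by norm continuous cocycles in $1+B$. By a diagonal argument it passes to inductive limits with injective equivariant connecting maps.
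\end{defn}

\begin{defn}\label{Dstab}
A $G$-algebra is \emph{stabilized} if it has the form $B=B_0\otimes\K_G\otimes\E$. It then has finite nuclear dimension, by Theorem \ref{OA}. By Remark \ref{Wfacts} and Fell absorption, $B$ is equivariantly isomorphic to its tensor product with each of $Q$, $\K$, $\K_G$, and $\E$, compatibly with the identification of trace cones.

Let $B$ be stabilized, let $D$ be a $G$-algebra, and let $\phi,\psi:D\to B_\infty$ be equivariant homomorphisms. Form $\phi\oplus\psi$ using Cuntz isometries $s_1,s_2\in\mathrm M(\K)\subseteq\mathrm M(B)$. Write $\phi\lesssim\psi$ if $v^*\psi(\cdot)v=\phi$ for some fixed contraction $v\in B_\infty$. Write $\phi\sim\psi$ if $v$ can be chosen so that also $v\phi(\cdot)v^*=\psi$. Equivalent maps have the same limit traces.
\end{defn}

The next lemma is standard when $G$ is trivial (cf.\ Section 3 of \cite{Ga}).

\begin{lem}\label{basic}
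Let $\phi,\psi$ be as in Definition \ref{Dstab}.
\begin{enumerate}
\item If $v$ implements $\phi\lesssim\psi$, then $\psi(a)v=v\phi(a)$ and $v^*v\phi(a)=\phi(a)$ for all $a$. Moreover, $\psi\sim\phi\oplus\theta$ for some equivariant homomorphism $\theta$.
\item If $\phi\sim\psi$, then $\psi=\Ad u\circ\phi$ for a fixed unitary $u\in1+B_\infty$.
\item For each $k\ge1$, $\phi$ is equivalent to the sum of $k$ copies of an equivariant homomorphism, denoted by $\phi/k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $d=\psi(a)v-v\phi(a)$ one computes $d^*d=\phi(a)^*(v^*v-1)\phi(a)\le0$. This gives both identities. It follows that $\theta=(1-vv^*)\psi(\cdot)$ is an equivariant homomorphism. The coisometry $vs_1^*+(1-vv^*)^{1/2}s_2^*$, multiplied on the left by a fixed local unit for $\psi(D)$, implements the equivalence.

(2) Let $v$ implement $\phi\sim\psi$. Choose a sequence $s$ of isometries in $\mathrm M(\K)$ whose ranges move to infinity so fast that $s^*$ annihilates the separable algebra generated by $v$, $\phi(D)$, and $\psi(D)$. The fixed contractions $v_1=sv^*v$ and $v_2=sv^*$ have square zero. So
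$$u_j=v_j-v_j^*+(1-v_j^*v_j-v_jv_j^*)^{1/2}$$
is a fixed unitary in $1+B_\infty$. We have $u_1\phi(a)=v_1\phi(a)$ and $u_2\psi(a)=v_2\psi(a)$. Hence $\Ad u_1\circ\phi=s\phi(\cdot)s^*=\Ad u_2\circ\psi$.

(3) Since $Q$ is strongly self-absorbing, we may identify $B\otimes Q$ with $B$ so that $b\mapsto b\otimes1$ is approximately inner through fixed unitary multipliers. Then $\phi\otimes1\sim\phi$, by a diagonal argument. Put $\phi/k=\phi\otimes q$, where $q\in Q$ is a projection of trace $1/k$.
\end{proof}

\section{A comparison theorem}\label{Scomp}

We use the following theorem of Robert (Theorem 1 of \cite{Ro1}). If $b,c\in B_+$ and $\tau(b)\le\tau(c)$ for all $\tau\in\T(B)$, then for each $\ep>0$ there are $z_i\in B$ with $\sum z_i^*z_i=(b-\ep)_+$ and $\sum z_iz_i^*\le c$, the series converging in norm.

\begin{lem}\label{CP}
Let $b=(b_n)$ and $c=(c_n)$ be sequences of positive contractions in $B$ such that $\tau(b)\le\tau(c)$ for every limit trace. Then there are finite tuples $(z_{n,i})_i$ in $B$ with
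$$\sum_iz_{n,i}^*z_{n,i}\le b_n,\qquad\sum_iz_{n,i}z_{n,i}^*\le c_n,\qquad\Big\|\sum_iz_{n,i}^*z_{n,i}-b_n\Big\|\to0.$$
\end{lem}

\begin{proof}
Fix $\ep>0$. We claim that, for all large $n$, $\sigma((b_n-\ep)_+)\le\sigma(c_n)$ for all $\sigma\in\T(B)$. Otherwise, after rescaling, there are traces with $\tau_n(c_n)\le1\le\tau_n((b_n-\ep)_+)$ for infinitely many $n$. Since $(b_n-\ep/2)_+\ge(1+\ep/2)(b_n-\ep)_+$, these give a limit trace with $\tau(c)\le1<\tau(b)$, a contradiction. Now apply Robert's theorem, truncate the series, and let $\ep$ tend to zero slowly.
\end{proof}

\begin{defn}
A \emph{family} $x$ is a sequence of finite tuples $(x_{n,i})_i$ in $B$ for which the sequences
$$x^*x:=\Big(\sum_ix_{n,i}^*x_{n,i}\Big)_n\quad\text{and}\quad xx^*:=\Big(\sum_ix_{n,i}x_{n,i}^*\Big)_n$$
are bounded. Regard these as elements of $\ell^\infty(B)/c_0(B)$, and put $\|x\|=\max(\|x^*x\|,\|xx^*\|)^{1/2}$. Modulo families of norm zero, one can multiply entrywise on either side by elements of $\ell^\infty(B)/c_0(B)$. Both $x^*x$ and $xx^*$ are additive under concatenation.
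\end{defn}

\begin{lem}\label{family}
Let $D$ be separable with finite nuclear dimension. Let $\phi,\psi:D\to\ell^\infty(B)/c_0(B)$ be homomorphisms with $\tau\phi\le\tau\psi$ for every limit trace $\tau$. Then there is a family $x$ such that
\begin{equation}\label{fam}
\|x\|\le1,\qquad x\phi(a)=\psi(a)x,\qquad x^*x\,\phi(a)=\phi(a),\qquad a\in D.
\end{equation}
\end{lem}

\begin{proof}
By a diagonal argument it suffices to obtain \eqref{fam} approximately on a finite set $\mathcal F$. Let $\ep>0$.

{\bf Step 1}: The case $D=C_0((0,1],F)$, with $F$ finite dimensional.

This algebra is projective (\cite{Lo}), so we may lift $\phi$ and $\psi$ to sequences of homomorphisms $\phi_n$ and $\psi_n$. Choose finitely many $f_l\in C_c((0,1])_+$ and points $t_l$ such that $\sum f_l\le1$ and, for $a\in\mathcal F$,
$$\Big\|\sum_lf_la-a\Big\|<\ep,\qquad\|a(t)-a(t_l)\|<\ep\quad(t\in\supp f_l).$$
Let $h\in C_0((0,1])$ be a positive contraction equal to $1$ on every $\supp f_l$.

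Fix $l$ and a summand of $F$ with matrix units $e_{jk}$. Apply Lemma \ref{CP} to $\phi_n(f_l\otimes e_{11})$ and $\psi_n(f_l\otimes e_{11})$, and replace each resulting $z_{n,i}$ by
$$\sum_j\psi_n(h\otimes e_{j1})\,z_{n,i}\,\phi_n(h\otimes e_{1j}).$$
Concatenate over the summands of $F$ to get a family $x_l$. The inequalities of Lemma \ref{CP} hold for each $n$, so they control the supports of the $z_{n,i}$ exactly. It follows that
$$x_l^*x_l=\phi(f_l\otimes1),\qquad x_lx_l^*\le\psi(f_l\otimes1),\qquad x_l\phi(h\otimes y)=\psi(h\otimes y)x_l\quad(y\in F),$$
and that $x_l\phi(a')=\psi(a')x_l=0$ whenever $a'$ vanishes on $\supp f_l$.

Let $x$ be the concatenation of the $x_l$. Then $\|x\|\le1$ and $\|x^*x\phi(a)-\phi(a)\|<\ep$ for $a\in\mathcal F$. Write $a=h\otimes a(t_l)+a_l+a_l'$, where $\|a_l\|\le\ep$ and $a_l'$ vanishes on $\supp f_l$. Then $x\phi(a)-\psi(a)x$ is the concatenation of the families $x_l\phi(a_l)-\psi(a_l)x_l$. We have
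$$\sum_l\phi(a_l)^*x_l^*x_l\phi(a_l)=\phi\Big(\sum_lf_la_l^*a_l\Big)\le\ep^2,\qquad\sum_lx_l\phi(a_la_l^*)x_l^*\le\ep^2xx^*,$$
and similarly for $\psi$. Hence $\|x\phi(a)-\psi(a)x\|\le2\ep$.

{\bf Step 2}: The general case.

Let $N$ be the nuclear dimension of $D$. We use Lemma 5.2 of \cite{EGLN}, the non-unital form of Proposition 4.2 of \cite{Wi}. It gives completely positive approximations of the identity of $\widetilde D$ through algebras $F_0\oplus\dots\oplus F_N\oplus\mathbb C$. Their components $\vartheta_j:\widetilde D\to F_j$ and $\eta_j:F_j\to D$ are contractive, each $\eta_j$ has order zero, and $\|\eta_j\vartheta_j(1)a-\eta_j\vartheta_j(a)\|$ is arbitrarily small on a given finite set.

Put $d_j=(\eta_j\vartheta_j(1))^{1/2}$ and $C_j=C^*(\eta_j(F_j))$, so that $d_j\in C_j$. Take adjoints and approximate the square root by polynomials. For a sufficiently good approximation we obtain, for $a\in\mathcal F$,
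$$\|[d_j,a]\|<\ep,\quad\operatorname{dist}(d_ja,C_j)<\ep,\quad\Big\|\sum_jd_j^2\Big\|<1+\ep,\quad\Big\|\sum_jd_j^2a-a\Big\|<\ep.$$

Since $C_j$ is a quotient of $C_0((0,1],F_j)$, Step 1 gives a family $x_j$ satisfying \eqref{fam} on $C_j$. Put $y_j=x_j\phi(d_j)=\psi(d_j)x_j$. Then
$$y_j^*y_j=\phi(d_j^2),\qquad y_jy_j^*\le\psi(d_j^2),\qquad\|y_j\phi(a)-\psi(a)y_j\|\le3\ep\quad(a\in\mathcal F).$$
As $N$ does not depend on $\ep$, the concatenation of $y_0,\dots,y_N$ is the required approximate solution.
\end{proof}

The next theorem replaces the family by a single operator and, at the same time, makes it invariant. The price is one extra copy of $\psi$.

\begin{thm}[cf.\ \cite{HT1}]\label{comparison}
Let $(D,\alpha)$ be a $G$-algebra of finite nuclear dimension, and let $(B,\beta)$ be stabilized and freely shift-absorbing. Let $\phi,\psi:D\to B_\infty$ be equivariant homomorphisms with $\tau\phi\le\tau\psi$ for every limit trace $\tau$. Then
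$$\phi^{\oplus m}\lesssim\psi^{\oplus(m+1)},\qquad m\ge1.$$
\end{thm}

\begin{proof}
Choose vectors $\delta_{ipq}\in\ell^2$, for $i\ge1$, $1\le p\le m+1$, and $1\le q\le m$, which together with their complex conjugates form an orthonormal system. For $y=\sum_kb_k\otimes f_k\in B\odot C_c(G)$ and $\delta\in\ell^2$, put $\ell(y,\delta)=\sum_kb_k\otimes\ell(f_k\otimes\delta)$. Then
$$\ell(y,\delta)^*\ell(y',\delta')=\langle\delta',\delta\rangle\int y(g)^*y'(g)\,dg,$$
so the definition extends to $y\in C_c(G,B)$.

For a finite tuple $y=(y_i)$ in $C_c(G,B)$, define $(m+1)\times m$ matrices by
$$L(y)_{pq}=\sum_i\ell(y_i,\delta_{ipq}),\qquad R(y)_{pq}=\sum_i\ell(y_i^*,\bar\delta_{ipq})^*,\qquad X(y)=L(y)+R(y),$$
where $y_i^*(g)=y_i(g)^*$. The entries of $X(y)$ lie in $B\otimes\SG$, and
\begin{equation}\label{LR}
L(y)^*L(y)=(m+1)\sum_i\int y_i^*y_i\otimes1_m,\qquad R(y)R(y)^*=m\sum_i\int y_iy_i^*\otimes1_{m+1}.
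\end{equation}
In particular, $\|X(y)\|$ is bounded in terms of these two integrals, independently of the length of the tuple. The map $X$ is $B$-bimodular. An element $h\in G$ sends $X(y)$ to $X(y')$, where $y_i'(g)=\beta_h(y_i(h^{-1}g))$.

Take $x$ from Lemma \ref{family}, and lifts $\phi_n,\psi_n$ as in Definition \ref{Dseq}. For $f\in C_c(G)_+$ with $\|f\|_2=1$, put
$$y_{n,i}(g)=f(g)\beta_g(x_{n,i}),\qquad X_n=X((y_{n,i})_i).$$
Applying $h\in G$ to $X_n$ only replaces $f$ by $\lambda_hf$. So, by \eqref{LR}, $h$ moves $X_n$ by at most a constant times $\|\lambda_hf-f\|_2$.

The asymptotic relations expressed by \eqref{fam} hold uniformly on the compact set $\{\alpha_g^{-1}(a):g\in\supp f\}$. Applying $\beta_g$, and using equivariance and \eqref{LR}, we get
$$\|X_n\phi_n(a)-\psi_n(a)X_n\|\to0,\qquad\Big\|\sum_i\int y_{n,i}^*y_{n,i}\cdot\phi_n(a)-\phi_n(a)\Big\|\to0.$$
Here $\phi_n(a)$ and $\psi_n(a)$ act diagonally.

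Since $G$ is amenable, we can let $f$ run slowly through a sequence of approximately invariant unit vectors. Then $X=(X_n)$ is a fixed matrix over $(B\otimes\SG)_\infty$ with $X\phi(a)=\psi(a)X$. In a larger sequence algebra we have $X=L+R$, where
$$L^*L\phi(a)=(m+1)\phi(a),\qquad\|R\|\le\sqrt m.$$
Represent that algebra faithfully. On the essential subspace of $\phi^{\oplus m}$, the operator $X$ is bounded below by $c=\sqrt{m+1}-\sqrt m$. Also, $X^*X$ commutes with $\phi^{\oplus m}(D)$. Hence
$$v=X\max(X^*X,c^2)^{-1/2}$$
is a fixed contraction with $v^*\psi^{\oplus(m+1)}(\cdot)v=\phi^{\oplus m}$.

Finally, represent $v$ by contractive matrices $v_n$ over $B\otimes\SG$. The homomorphism $\Theta$ of Definition \ref{Dshift} is equivariant and is the identity on $B$. So $\Theta(v_n)$ satisfies the same approximate relations with $\phi_n$, $\psi_n$, and the action as $v_n$ does. Take a sufficiently late term of a representing sequence of each $\Theta(v_n)$. This gives the required fixed contraction over $B_\infty$.
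\end{proof}

\section{Stable uniqueness and a uniqueness theorem}

We need two kinds of domain:
\begin{enumerate}
\item[(a)] $D$ is a stabilized $G$-algebra;
\item[(b)] $D=C_0([0,\infty),A)$, where $A$ is stabilized and $G$ acts pointwise.
\end{enumerate}
Both have finite nuclear dimension (Theorem \ref{OA}, and Proposition 2.3 of \cite{WZ}). For $s\ge0$, let $\rho_s=\id_D$ in case (a), and let $\rho_s(y)=y(\cdot+s)$ in case (b).

\begin{lem}\label{stable}
For every finite set $\mathcal F\subseteq D$ and $\ep>0$, there are $s_1,\dots,s_n\ge0$ and a fixed unitary multiplier $w$ of $\mathrm M_{n+1}(D)$ such that
$$\|w^*\diag(a,\rho_{s_1}(a),\dots,\rho_{s_n}(a))w-\diag(0,\rho_{s_1}(a),\dots,\rho_{s_n}(a))\|<\ep,\qquad a\in\mathcal F.$$
\end{lem}

\begin{proof}
In case (a), we use Theorem 3.4 of \cite{EGLN} (which builds on \cite{DE}). It concerns two nuclear homomorphisms from a separable non-unital C*-algebra to a separable C*-algebra which have the same class in $\mathrm{KK}_{\mathrm{nuc}}$. It says that they become unitarily equivalent, to within $\ep$ on a given finite set, after finitely many copies of any given full homomorphism are added. Apply this to $\id_\E$ and $0$, with $\id_\E$ as the full homomorphism, and tensor the unitary with the unit of the other factors of $D$.

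In case (b), $s\mapsto\rho_s$ is a homotopy from $\id_D$ to $0$, and we argue as in \cite{Vo}. Choose $0=s_0<s_1<\dots<s_n$ with $\|\rho_{s_j}(a)-\rho_{s_{j-1}}(a)\|<\ep$ and $\|\rho_{s_n}(a)\|<\ep$ on $\mathcal F$. A cyclic permutation matrix then serves as $w$.
\end{proof}

\begin{thm}\label{uniq}
Let $D$ be as in {\rm(a)} or {\rm(b)}, and let $B$ be stabilized and freely shift-absorbing. Let $\phi,\psi:D\to B_\infty$ be equivariant homomorphisms. Suppose that $\tau\phi=\tau\psi$ and $\tau\phi\rho_s\le\tau\phi$ for every limit trace $\tau$ and every $s\ge0$. Then $\phi\sim\psi$.
\end{thm}

\begin{proof}
Fix a finite set $\mathcal F\subseteq D$, a compact set $K\subseteq G$, and $\ep>0$. Write $\phi_1\approx_\ep\phi_2$ if some contraction $v\in B_\infty$ satisfies
$$\|v^*\phi_2(a)v-\phi_1(a)\|<\ep,\qquad\|v\phi_1(a)v^*-\phi_2(a)\|<\ep,\qquad\|\beta_g(v)-v\|<\ep$$
for $a\in\mathcal F$ and $g\in K$. This relation is symmetric, respects $\sim$ and the addition of a common summand, and is transitive with the errors added. By a diagonal argument, it suffices to show that $\phi\approx_{2\ep}\psi$.

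Take $s_1,\dots,s_n$ and $w$ from Lemma \ref{stable}. For any equivariant homomorphism $\theta:D\to B_\infty$, put $\theta^\sharp=\bigoplus_j\theta\rho_{s_j}$. Then
\begin{equation}\label{swallow}
\theta\oplus\theta^\sharp\approx_\ep\theta^\sharp.
\end{equation}
Indeed, use the contraction $\theta(dw)$, with $d$ far along an asymptotically invariant approximate unit of $\mathrm M_{n+1}(D)$. Note that $n$ does not depend on $\theta$.

Put $k=2n+1$, $\chi_0=(\phi/k)^{\oplus n}$, and $\chi=\chi_0\oplus\chi_0$. Theorem \ref{comparison}, applied to $\phi/k$ and $\psi/k$ with $m=2n$, gives $\chi\lesssim\psi$. So $\psi\sim\chi\oplus\theta$ for some $\theta$. For every limit trace $\tau$ and $a\in D_+$,
$$\tau\theta(a)\le\tfrac1k\,\tau\phi(a).$$
This follows by subtraction if $\tau\phi(a)$ is finite, and is trivial otherwise. Consequently
$$\tau\theta^\sharp\le\tfrac nk\,\tau\phi=\tau\chi_0.$$
Theorem \ref{comparison} with $m=1$ now gives $\theta^\sharp\lesssim\chi$, say $\chi\sim\theta^\sharp\oplus\chi'$. By \eqref{swallow},
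$$\psi\sim\theta\oplus\theta^\sharp\oplus\chi'\approx_\ep\theta^\sharp\oplus\chi'\sim\chi.$$
The same argument with $\phi$ in place of $\psi$ gives $\phi\approx_\ep\chi$.
\end{proof}

\section{F\o lner projections and an existence theorem}\label{Sex}

When $G$ is not discrete, a F\o lner set does not give a compact operator on $L^2(G)$. We first construct a substitute. Norms with subscripts $1$ and $2$ on operators are Schatten norms.

\begin{lem}\label{Folner}
For every compact $K\subseteq G$ and $\delta>0$ there is a compact $\Omega\subseteq G$ with the following property. For every open neighbourhood $V$ of the identity, there are finitely many disjoint Borel sets $\Omega_i\subseteq\Omega$ with $\Omega_i^{-1}\Omega_i\subseteq V$, and a non-zero projection $P\in\bigoplus_i\K(L^2(\Omega_i))$, such that
$$\int_K\|\lambda_gP\lambda_g^*-P\|_2^2\,dg\le\delta\Tr P.$$
\end{lem}

\begin{proof}
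Choose $\eta\in(0,1)$ with $2|K|\sqrt{3\eta}<\delta(1-\eta)$. Choose $\chi\in C_c(G)_+$ with $\int\chi=1$ and $\int|\lambda_g\chi-\chi|<\eta$ for $g\in K$. Let $\Omega$ be a compact neighbourhood of $\supp\chi$.

Given $V$, inner regularity provides finitely many disjoint compact sets $Y_i\subseteq\supp\chi$ with $Y_i^{-1}Y_i\subseteq V$ whose union $Y$ satisfies $\int_Y\chi>1-\eta$. For a small open neighbourhood $U$ of the identity, the sets $\Omega_i=Y_iU$ are disjoint, lie in $\Omega$, and satisfy $\Omega_i^{-1}\Omega_i\subseteq V$. Let $p$ be a rank one projection on $L^2(U)$, and put
$$S=\int_Y\chi(h)\lambda_hp\lambda_h^*\,dh\in\bigoplus_i\K(L^2(\Omega_i)).$$
Then $1-\eta<\Tr S\le1$, and $\|\lambda_gS\lambda_g^*-S\|_1\le3\eta$ for $g\in K$.

Put $P_t=1_{(t,\infty)}(S)$ for $t>0$. Connes' inequality (Section I.2 of \cite{Co}) and the Powers--St\o rmer inequality give
$$\int_0^\infty\|\lambda_gP_t\lambda_g^*-P_t\|_2^2\,dt\le2\|\lambda_gS^{1/2}\lambda_g^*-S^{1/2}\|_2\le2\sqrt{3\eta},\qquad g\in K.$$
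Integrate over $K$. Since $\int_0^\infty\Tr P_t\,dt=\Tr S$, some non-zero $P_t$ satisfies the conclusion.
\end{proof}

For the rest of this section, $(A,\alpha)$ and $(B,\beta)$ are stabilized $G$-algebras. Also, $\phi:A\to B$ is a homomorphism, \emph{not} assumed equivariant, which induces an equivariant map $\T(B)\to\T(A)$. Thus the homomorphisms $\phi_g=\beta_g\phi\alpha_g^{-1}$ satisfy
\begin{equation}\label{sametr}
\sigma\phi_g=\sigma\phi,\qquad\sigma\in\T(B),\ g\in G.
\end{equation}
Let $\Pi(a)\in\mathrm M(\K_G\otimes B)$ be multiplication by $g\mapsto\phi_g(a)$ on $L^2(G,B)$. Since $\beta_h\phi_{h^{-1}g}=\phi_g\alpha_h$, the homomorphism $\Pi$ is equivariant.

\begin{lem}\label{cutoff}
There are positive contractions $e_n\in\K_G$, projections $P_n\in\K_G$ of rank $N_n\ge1$, orthonormal bases $(\xi_{n,j})_j$ of their ranges, and points $g_{n,j}\in G$, such that:
\begin{enumerate}
\item $(e_n)$ is a fixed element of $(\K_G)_\infty$, and $\|[e_n\otimes1,\Pi(a)]\|\to0$ for $a\in A$;
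\item for every $\ep>0$, the operator $e_n-P_n$ has $o(N_n)$ singular values larger than $\ep$;
\item for $a\in A$, $\|\phi_g(a)-\phi_{g_{n,j}}(a)\|\to0$, uniformly in $j$ and in $g$ with $\xi_{n,j}(g)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose increasing compact sets $K_n\ni1$ whose interiors cover $G$, and increasing finite sets $\mathcal F_n$ with dense union in $A$. Let $\Omega^{(n)}$ be given by Lemma \ref{Folner} for $K_n$ and $1/n$. Next choose $V_n$ such that $\|\phi_g(a)-\phi_{g'}(a)\|<1/n$ whenever $a\in\mathcal F_n$, $g,g'\in K_n\Omega^{(n)}$, and $g^{-1}g'\in V_n$. Let $P_n$ be the projection which the lemma gives for $V_n$. A basis adapted to the sets $\Omega_i$ satisfies (3).

For $h\in K_n$, the projection $\lambda_hP_n\lambda_h^*$ is block diagonal for the sets $h\Omega_i$. Therefore
\begin{equation}\label{local}
\|[\lambda_hP_n\lambda_h^*\otimes1,\Pi(a)]\|\le2/n,\qquad h\in K_n,\ a\in\mathcal F_n.
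\end{equation}

Let $J$ be the closed ideal of $\ell^\infty(\K_G)/c_0(\K_G)$ consisting of the sequences which, for every $\ep>0$, have $o(N_n)$ singular values larger than $\ep$. Put $P=(P_n)$. Fix $f\in C_c(G)_+$ with $\int f=1$, and put
$$q=\Big(\int f(g)\lambda_gP_n\lambda_g^*\,dg\Big)_n\in(\K_G)_\infty.$$
By Lemma \ref{Folner} and the Cauchy--Schwarz inequality, $\lambda_hq\lambda_h^*-P\in J$ for every $h\in G$. The translates of $q$ generate a separable invariant algebra $C$, which commutes with $\Pi(A)$ by \eqref{local}.

Let $(u_k)$ be an asymptotically invariant approximate unit of $C\cap J$. Since $\lambda_hq\lambda_h^*-q\in C\cap J$, the positive contractions $(1-u_k)q(1-u_k)$ are asymptotically invariant, uniformly on compact sets. Each commutes with $\Pi(A)$ and equals $P$ modulo $J$. A diagonal argument gives $(e_n)$.
\end{proof}

\begin{lem}\label{cone}
There is an equivariant homomorphism $\Phi:C_0([0,\infty),A)\to B_\infty$ such that, for every limit trace $\tau$ and every $y\ge0$,
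\begin{equation}\label{Leb}
\tau\Phi(y)=\int_0^\infty\tau\phi(y(u))\,du.
\end{equation}
\end{lem}

\begin{proof}
For $f\in C_0([0,\infty))$, define $\hat f\in C_0((0,1])$ by $\hat f(t)=f(-\log t)$. The algebra $Q$ contains a self-adjoint element with Lebesgue distribution on $[0,1]$. Taking a direct sum of functions of it, and tensoring with a projection of trace $1/N_n$, we obtain positive contractions $k_n\in Q\otimes\K$ with
$$\Tr\hat f(k_n)=\frac1{N_n}\int_0^\infty f,\qquad f\ge0.$$
Identify $B$ with $\K_G\otimes(Q\otimes\K)\otimes B$. By Lemma \ref{cutoff}(1), the formula
$$\Phi(f\otimes a)=\big(\hat f(e_n\otimes k_n)\Pi(a)\big)_n$$
defines an equivariant homomorphism.

Both sides of \eqref{Leb} are lower semicontinuous traces. By Lemma \ref{product}, it suffices to consider $y=f\otimes a$, where $f$ and $a$ are positive contractions and $f\ne0$ has compact support. Let $\tau$ be defined by $(\tau_n)$ and $\omega$; we also write $\tau_n$ for $\Tr\otimes\tau_n$. Put
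$$r_n=\hat f(e_n\otimes k_n),\qquad b_n=r_n^{1/2}\Pi(a)r_n^{1/2},$$
so that $(b_n)$ represents $\Phi(f\otimes a)$.

{\bf Upper bound.} Let $\zeta$ be a unit eigenvector of $e_n$ with eigenvalue $t>0$. The corresponding diagonal entry of $b_n$ is
$$\hat f(tk_n)\otimes\int|\zeta(g)|^2\phi_g(a)\,dg.$$
The second factor is a limit of convex combinations of the $\phi_g(a)$. By \eqref{sametr} and lower semicontinuity, its trace is at most $\tau_n\phi(a)$. The first factor has trace $N_n^{-1}\int_0^\infty f(u-\log t)\,du\le N_n^{-1}\int f$, and it vanishes when $t$ is below a positive constant depending only on $f$. By Lemma \ref{cutoff}(2), at most $N_n+o(N_n)$ eigenvalues contribute. Hence
$$\tau\Phi(f\otimes a)\le\lim_{n\to\omega}\tau_n(b_n)\le\int f\cdot\lim_{n\to\omega}\tau_n\phi(a).$$
Apply this to $(a-\ep)_+$ and let $\ep\to0$, to get $\tau\Phi(f\otimes a)\le\int f\cdot\tau\phi(a)$.

{\bf Lower bound.} Fix $\ep>0$. By Lemma \ref{cutoff}(2), $\sum_j\|e_n\xi_{n,j}-\xi_{n,j}\|^2=o(N_n)$. Combine this with Lemma \ref{cutoff}(3). For all but $o(N_n)$ indices $j$, the diagonal entry of $b_n$ at $\xi_{n,j}$ is then within $\ep$ of $\hat f(k_n)\otimes\phi_{g_{n,j}}(a)$. For such $j$, in the unitization,
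$$z:=\hat f(k_n)\otimes\phi_{g_{n,j}}(a)-2\ep\le c,$$
where $c$ is the diagonal entry of $(b_n-\ep)_+$ at $\xi_{n,j}$. Multiply this inequality on both sides by $z_+^{1/k}$, apply $\tau_n$, and let $k\to\infty$. This gives $\tau_n(z_+)\le\tau_n(c)$.

Put $\delta=\sqrt{2\ep}$. Since $(st-2\ep)_+\ge(s-\delta)_+(t-\delta)_+$ for $s,t\ge0$, it follows from \eqref{sametr} that
$$\tau_n(c)\ge\frac1{N_n}\int(f-\delta)_+\cdot\tau_n\phi((a-\delta)_+).$$
Sum over these $j$, let $n\to\omega$, and then let $\ep\to0$. We obtain $\tau\Phi(f\otimes a)\ge\int f\cdot\tau\phi(a)$.
\end{proof}

\begin{thm}\label{exist}
If $B$ is freely shift-absorbing, then there is an equivariant homomorphism $\Psi:A\to B_\infty$ with $\tau\Psi=\tau\phi$ for every limit trace $\tau$.
\end{thm}

\begin{proof}
Take $\Phi$ from Lemma \ref{cone} and $\kappa_1,\kappa_2$ from Remark \ref{Wfacts}. Put $\Phi_j(y)=\Phi(y(\cdot/\kappa_j))$. By \eqref{Leb}, $\tau\Phi_j=\kappa_j\tau\Phi$ and $\tau\Phi\rho_s\le\tau\Phi$. Since $\kappa_1+\kappa_2=1$, case (b) of Theorem \ref{uniq} gives
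$$\Phi\sim\Phi_1\oplus\Phi_2.$$
By Lemma \ref{basic}(1), there are fixed $v_1,v_2\in B_\infty$ with
\begin{equation}\label{Cuntz}
\Phi(y)v_j=v_j\Phi_j(y),\qquad v_k^*v_j\Phi_j(y)=\delta_{jk}\Phi_j(y),\qquad(v_1v_1^*+v_2v_2^*)\Phi(y)=\Phi(y).
\end{equation}

Represent $B_\infty$ faithfully, and let $H$ be the essential subspace of $\Phi(C_0((0,\infty),A))$. On $H$ we have $\Phi(f\otimes a)=f(h)\pi(a)$, where $h$ is a non-singular positive self-adjoint operator and $\pi$ is a representation of $A$ commuting with it. By \eqref{Cuntz}, $H$ reduces $v_1$ and $v_2$. Their restrictions $S_1,S_2$ to $H$ are Cuntz isometries which commute with $\pi(A)$ and satisfy $f(h)S_j=S_jf(h/\kappa_j)$. In other words,
$$h^{-it}S_jh^{it}=\kappa_j^{it}S_j.$$
So we obtain a representation of $\mathcal O_2\rtimes\R$ commuting with $\pi(A)$, and hence a representation $\Psi'$ of $(\mathcal O_2\rtimes\R)\otimes A$. Extend it by zero on $H^\perp$.

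Identify $C^*(\R)$ with $C_0((0,\infty))$ by means of the variable $h$. If $w$ is a word in the generators of $\mathcal O_2$ and their adjoints, then $\Psi'(wf\otimes a)$ is the same word in the $v_j$ and $v_j^*$, multiplied by $\Phi(f\otimes a)$. Such elements $wf\otimes a$ span a dense subspace. Hence $\Psi'$ takes values in $B_\infty$ and is equivariant.

Fix a non-zero $f_0\in C_c((0,\infty))_+$. It lies in the Pedersen ideal of $\mathcal O_2\rtimes\R$, so we may choose the isomorphism \eqref{KKpic} with $\Tr f_0=\int f_0$. For $a\in A_+$, the trace $\tau\Psi'(\cdot\otimes a)$ on $\E$ equals $c\Tr$ for some $c\in[0,\infty]$. Evaluating at $f_0$ and using \eqref{Leb}, we find that $c=\tau\phi(a)$. By Lemma \ref{product}, $\tau\Psi'=\Tr\otimes\tau\phi$. Now compose $\Psi'$ with the isomorphism $A\cong\E\otimes A$ of Definition \ref{Dstab}.
\end{proof}

\section{An isomorphism theorem}

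We use the terminology of \cite{Sz1}. A \emph{proper cocycle morphism} $(\psi,u):(A,\alpha)\to(B,\beta)$ consists of a homomorphism $\psi$ and a norm continuous unitary $\beta$-cocycle $u:G\to1+B$ with $\Ad u_g\circ\beta_g\circ\psi=\psi\circ\alpha_g$. Composition is given by $(\psi',u')\circ(\psi,u)=(\psi'\psi,\psi'(u)u')$.

Say that $u$ is a \emph{limit of coboundaries} if $w_n\beta_g(w_n^*)\to u_g$, uniformly on compact sets, for some unitaries $w_n\in1+B$. An endomorphism $(\psi,u)$ is \emph{properly approximately inner} if the $w_n$ can be chosen so that also $\Ad w_n\to\psi$ pointwise.

\begin{thm}[Section 4 of \cite{Sz1}]\label{twosided}
Let $(\psi,u):(A,\alpha)\to(B,\beta)$ and $(\psi',u'):(B,\beta)\to(A,\alpha)$ be proper cocycle morphisms between separable C*-algebras. If both compositions are properly approximately inner, then there is a cocycle conjugacy whose underlying isomorphism is approximately unitarily equivalent to $\psi$.
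\end{thm}

\begin{lem}\label{onesided}
Let $A$ and $B$ be stabilized, with $B$ freely shift-absorbing. Let $\phi:A\to B$ be a homomorphism inducing an equivariant map $\T(B)\to\T(A)$. Then there is a proper cocycle morphism $(\psi,u):A\to B$ which induces the same map on traces, and for which $u$ is a limit of coboundaries.
\end{lem}

\begin{proof}
Let $(\Psi_n)$ lift the map $\Psi$ of Theorem \ref{exist}. Every subsequence of $(\Psi_n)$ again defines an equivariant homomorphism with the same limit traces as $\phi$. By case (a) of Theorem \ref{uniq} and Lemma \ref{basic}(2), any two of these homomorphisms are conjugate by a fixed unitary in $1+B_\infty$.

Let $\mathcal F\subseteq A$ be finite, let $K\subseteq G$ be compact, and let $\ep>0$. It follows that, for all sufficiently large $m$ and $n$, there is a unitary $z\in1+B$ with
$$\|z\Psi_m(a)z^*-\Psi_n(a)\|<\ep\quad(a\in\mathcal F),\qquad\|\beta_g(z)-z\|<\ep\quad(g\in K).$$
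Indeed, a failure would produce two subsequences which are not conjugate.

Use this with exhausting sets and summable tolerances. After passing to a subsequence, we obtain unitaries $w_n=z_1\cdots z_{n-1}$ such that $\Ad w_n\circ\Psi_n$ converges pointwise and $w_n\beta_g(w_n^*)$ converges uniformly on compact sets. The limits $\psi$ and $u_g$ form a proper cocycle morphism. Considering limit traces with constant $\tau_n$, we see that $\psi$ and $\phi$ agree on traces.
\end{proof}

\begin{thm}\label{iso}
Let $(A,\alpha)$ and $(B,\beta)$ be $G$-algebras such that $\alpha\otimes\id_\E$ and $\beta\otimes\id_\E$ are freely shift-absorbing. Then these two actions are cocycle conjugate if and only if there is an equivariant isomorphism of topological cones $\Gamma:\T(B)\to\T(A)$. Every such $\Gamma$ is induced by a cocycle conjugacy.
\end{thm}

\begin{proof}
Inner automorphisms act trivially on traces, so the condition is necessary.

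For the converse, note that $\Ad\lambda\otimes\id_\E$ is cocycle conjugate to $\id_\E$ by a trace-preserving isomorphism. So we may replace $A$ and $B$ by their tensor products with $\K_G\otimes\E$. Both are now stabilized and freely shift-absorbing, and we must lift $\Gamma$ to a cocycle conjugacy between them.

By Theorem \ref{OA}, $\Gamma$ is induced by an isomorphism $\phi:A\to B$. Lemma \ref{onesided}, applied to $\phi$ and $\phi^{-1}$, gives proper cocycle morphisms $(\psi,u)$ and $(\psi',u')$ inducing $\Gamma$ and $\Gamma^{-1}$. Let $u$ and $u'$ be the limits of the coboundaries of $(w_n)$ and $(w_n')$. Then $\psi'(u)u'$ is the limit of the coboundaries of $z_n=\psi'(w_n)w_n'$. Consequently
$$a\mapsto(z_n^*\,\psi'\psi(a)\,z_n)_n$$
is an equivariant homomorphism $A\to A_\infty$. It has the same limit traces as the inclusion. By Theorem \ref{uniq} and Lemma \ref{basic}(2), it is implemented by a fixed unitary in $1+A_\infty$. Represent this by unitaries $y_n\in1+A$. The unitaries $z_ny_n$ show that $(\psi',u')\circ(\psi,u)$ is properly approximately inner. The other composition is treated in the same way, and Theorem \ref{twosided} applies.
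\end{proof}

\section{The model action and the case of arbitrary actions}

It remains to construct a freely shift-absorbing action on $\E$. We discretize the regular representation and substitute matrices for the semicircular variables. Let $\mathcal H_0$ be the space of finitely supported sequences in $C_c(G,\R)$, with the diagonal action $\lambda$. The elements $s(\xi)$, $\xi\in\mathcal H_0$, generate $\SG$ as a unital C*-algebra.

\begin{lem}\label{Y}
There is a compact metrizable $G$-space $Y$, with an invariant probability measure of full support, such that $C(Y)\otimes Q$ is freely shift-absorbing.
\end{lem}

\begin{proof}
Choose symmetric relatively compact open sets $V_n$ decreasing through a neighbourhood base at the identity. Choose increasing symmetric compact sets $K_n$ whose interiors cover $G$.

Let $\Delta_n\subseteq G$ be maximal such that the sets $xV_n$, $x\in\Delta_n$, are disjoint. There is a Borel partition $(C_x)_{x\in\Delta_n}$ of $G$ with $xV_n\subseteq C_x\subseteq xV_n^2$. Join distinct $x,x'\in\Delta_n$ if $x^{-1}x'\in K_n$. By comparison of volumes this graph has bounded degree, so it has a proper colouring $c$ with finitely many colours. For $\xi\in C_c(G,\R)$, put
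$$T_n\xi=\sum_{x\in\Delta_n}|C_x|^{-1/2}\Big(\int_{C_x}\xi\Big)\,\delta_{c(x)},$$
where the $\delta_c$ are orthonormal. Apply this to each of the first $n$ coordinates, to get a linear map $T_n:\mathcal H_0\to\R^{r_n}$.

Fix a compact set $M\subseteq G$. For large $n$ and every $g\in G$, the cells meeting $gM$ have distinct colours. On functions supported in $gM$, the map $T_n$ is then the conditional expectation onto the partition, followed by an isometry. Put $t_n(\xi)(g)=T_n\lambda_g\xi$. Since elements of $\mathcal H_0$ are uniformly continuous,
\begin{equation}\label{Gram}
\sup_{g\in G}|\langle t_n(\xi)(g),t_n(\eta)(g)\rangle-\langle\xi,\eta\rangle|\to0,\qquad\xi,\eta\in\mathcal H_0.
\end{equation}

Let $G$ act on functions by right translation. Then $t_n$ is equivariant. It is bounded from the $L^1$-norm to the supremum norm. For large $n$ it is also contractive from the $L^2$-norm on functions supported in $M$. Hence $(t_n(\xi))_n$ is equicontinuous under $G$. Moreover, the coordinates of all the $t_n(\xi)$ generate a separable unital algebra $C(Y_0)$ with a continuous action. By amenability, $Y_0$ has an invariant probability measure. Let $Y$ be its support.

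By \cite{HT2}, there are tuples of self-adjoint matrices in which the norm of every polynomial converges to its norm in a standard semicircular system. Write $Q=\bigotimes_nQ$. Choose self-adjoint $X_1^{(n)},\dots,X_{r_n}^{(n)}$ in the $n$-th factor for which these norms differ by less than $1/n$, for all polynomials with degree and coefficients at most $n$ in absolute value. This is possible because those polynomials form a compact set.

The norm of a polynomial in $s(\xi_1),\dots,s(\xi_k)$ depends only on the Gram matrix of the $\xi_i$, and depends on it continuously. So, by \eqref{Gram}, the formula
\begin{equation}\label{model}
s(\xi)\mapsto\Big(\sum_{i=1}^{r_n}t_n(\xi)_i\otimes X_i^{(n)}\Big)_n
\end{equation}
defines a unital equivariant homomorphism $\SG\to(C(Y)\otimes Q)_\infty$. Its range commutes with $C(Y)\otimes Q$, which gives the map $\Theta$ of Definition \ref{Dshift}.
\end{proof}

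\begin{thm}\label{main}
There is a trace-preserving, freely shift-absorbing action $\gamma$ of $G$ on $\W\otimes\K$ with the following property. For any actions $\alpha$ and $\beta$ of $G$ on separable nuclear C*-algebras $A$ and $B$, the actions $\alpha\otimes\gamma$ and $\beta\otimes\gamma$ are cocycle conjugate if and only if $\T(A)$ and $\T(B)$ are equivariantly isomorphic. Every equivariant isomorphism of these cones is induced by a cocycle conjugacy.
\end{thm}

\begin{proof}
Take $Y$ and its measure $\mu$ from Lemma \ref{Y}. The $G$-algebra $C=C(Y)\otimes\K_G\otimes\E$ is stabilized and freely shift-absorbing. Call its action $\sigma$. The faithful trace $\tau_0=\mu\otimes\Tr$ is invariant.

By Theorem A of \cite{Sc}, $C(Y)$ embeds in a simple unital AF algebra $D$ whose unique tracial state extends $\mu$. By Theorem \ref{OA}, there is a trace-preserving isomorphism $D\otimes\K_G\otimes\E\cong\K_G\otimes\E$. Let $\phi$ be the composition
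$$C\to D\otimes\K_G\otimes\E\cong1\otimes\K_G\otimes\E\subseteq C.$$
For $\tau\in\T(C)$, the restriction of $\tau$ to $1\otimes\K_G\otimes\E$ is $c(\tau)\Tr$ for some $c(\tau)\in[0,\infty]$, and $\tau\phi=c(\tau)\tau_0$. This map of cones is equivariant. So Lemma \ref{onesided} gives a proper cocycle endomorphism $(\psi,u)$ of $C$ with $\tau\psi=c(\tau)\tau_0$. In particular, $\psi$ is injective.

Put $u^{(0)}=1$ and $u^{(k+1)}=\psi(u^{(k)})u$. Then $\psi$ is equivariant from $\Ad u^{(k)}\circ\sigma$ to $\Ad u^{(k+1)}\circ\sigma$. The inductive limit $(L,\gamma_0)$ of these systems is freely shift-absorbing. By the continuity of $\T$ (\cite{ERS}), its traces are the sequences $(\tau_k)$ with $\tau_k=\tau_{k+1}\psi$. These are the constant sequences $c\tau_0$, $c\in[0,\infty]$, and all are invariant. By Theorem \ref{OA}, $L\otimes\E\cong\E$. Let $\gamma$ correspond to $\gamma_0\otimes\id_\E$.

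For any $\alpha$, the action $\alpha\otimes\gamma=(\alpha\otimes\gamma_0)\otimes\id_\E$ is freely shift-absorbing. Since $\gamma$ preserves the trace, the identification of its trace cone with $\T(A)$ is equivariant. The result now follows from Theorem \ref{iso}.
\end{proof}

\begin{cor}
For a $G$-algebra $(A,\alpha)$, if $\alpha\otimes\id_\E$ is freely shift-absorbing, then it is cocycle conjugate to $\alpha\otimes\gamma$.
\end{cor}

\begin{proof}
Apply Theorem \ref{iso} to $\alpha$ and $\alpha\otimes\gamma_0$.
\end{proof}

\begin{cor}
Let $A$ be a simple separable nuclear C*-algebra with a non-zero densely finite lower semicontinuous trace $\tau$, unique up to scaling. For an action $\alpha$ on $A$, write $\tau\alpha_g=m_\alpha(g)\tau$. Among such systems, the homomorphism $m_\alpha:G\to(0,\infty)$ is a complete invariant for the cocycle conjugacy class of $\alpha\otimes\gamma$, and every continuous homomorphism occurs. If $\alpha$ preserves $\tau$, then $\alpha\otimes\gamma$ is cocycle conjugate to $\gamma$.
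\end{cor}

\begin{proof}
Here $\T(A)=[0,\infty]$, so Theorem \ref{main} gives the classification. To realize a given homomorphism, compose its logarithm with the suitably rescaled dual flow of Remark \ref{Wfacts}.
\end{proof}

An action of $\R^k$ on $A$ has the \emph{Rokhlin property} if, for every integer $p\ge1$, there is an equivariant homomorphism $A\otimes C(\R^k/p\Z^k)\to A_\infty$ with $a\otimes1\mapsto a$. Every Rokhlin flow in the sense of Kishimoto (\cite{Ki}; see also \cite{Sz2}) has this property.

\begin{cor}\label{flows}
Let $\alpha$ and $\beta$ be Rokhlin actions of $\R^k$ on separable nuclear C*-algebras $A$ and $B$. Then $\alpha\otimes\id_{\W\otimes\K}$ and $\beta\otimes\id_{\W\otimes\K}$ are cocycle conjugate if and only if $\T(A)$ and $\T(B)$ are equivariantly isomorphic.
\end{cor}

\begin{proof}
In the proof of Lemma \ref{Y}, take the cells to be cubes of side $1/n$, coloured by their classes modulo $n\Z^k$. The $n$-th term of \eqref{model} then lies in $C(\R^k/n\Z^k)\otimes Q$. The Rokhlin property and a diagonal argument show that $\alpha\otimes\id_Q$ and $\beta\otimes\id_Q$ are freely shift-absorbing. Since $Q\otimes\E\cong\E$, Theorem \ref{iso} applies.
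\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} E. Blanchard and E. Kirchberg, \emph{Non-simple purely infinite C*-algebras: the Hausdorff case}, J. Funct. Anal. \textbf{207} (2004), 461--513.

\bibitem{Co} A. Connes, \emph{Classification of injective factors}, Ann. of Math. (2) \textbf{104} (1976), 73--115.

\bibitem{DE} M. Dadarlat and S. Eilers, \emph{Asymptotic unitary equivalence in KK-theory}, K-Theory \textbf{23} (2001), 305--322.

\bibitem{De} A. Dean, \emph{A continuous field of projectionless C*-algebras}, Canad. J. Math. \textbf{53} (2001), 51--72.

\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin, and Z. Niu, \emph{The classification of simple separable KK-contractible C*-algebras with finite nuclear dimension}, J. Geom. Phys. \textbf{158} (2020), 103861.

\bibitem{ERS} G. A. Elliott, L. Robert, and L. Santiago, \emph{The cone of lower semicontinuous traces on a C*-algebra}, Amer. J. Math. \textbf{133} (2011), 969--1005.

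\bibitem{Ga} J. Gabe, \emph{A new proof of Kirchberg's $\mathcal O_2$-stable classification}, J. Reine Angew. Math. \textbf{761} (2020), 247--289.

\bibitem{GS} J. Gabe and G. Szab\'o, \emph{The dynamical Kirchberg--Phillips theorem}, Acta Math. \textbf{232} (2024), 1--77.

\bibitem{Gar} E. Gardella, \emph{A classification theorem for amenable, strongly outer actions}, preprint, arXiv:2612.11494.

\bibitem{HT1} U. Haagerup and S. Thorbj\o rnsen, \emph{Random matrices and K-theory for exact C*-algebras}, Doc. Math. \textbf{4} (1999), 341--450.

\bibitem{HT2} U. Haagerup and S. Thorbj\o rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. (2) \textbf{162} (2005), 711--775.

\bibitem{Ja} B. Jacelon, \emph{A simple, monotracial, stably projectionless C*-algebra}, J. London Math. Soc. (2) \textbf{87} (2013), 365--383.

\bibitem{Ka} G. G. Kasparov, \emph{Equivariant KK-theory and the Novikov conjecture}, Invent. Math. \textbf{91} (1988), 147--201.

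\bibitem{Ki} A. Kishimoto, \emph{A Rohlin property for one-parameter automorphism groups}, Comm. Math. Phys. \textbf{179} (1996), 599--622.

\bibitem{KK} A. Kishimoto and A. Kumjian, \emph{Simple stably projectionless C*-algebras arising as crossed products}, Canad. J. Math. \textbf{48} (1996), 980--996.

\bibitem{Lo} T. A. Loring, \emph{Lifting solutions to perturbing problems in C*-algebras}, Fields Institute Monographs 8, Amer. Math. Soc., 1997.

\bibitem{Na1} N. Nawata, \emph{Equivariant Kirchberg--Phillips type absorption for the Razak--Jacelon algebra}, J. Funct. Anal. \textbf{285} (2023), 110088.

\bibitem{Na2} N. Nawata, \emph{Aperiodic automorphisms of the Razak--Jacelon algebra}, preprint, arXiv:2610.17543.

\bibitem{OA1} OpenAI, \emph{The trace cone classifies Razak--Jacelon stabilizations}, preprint (September 2026), \texttt{github.com/openai/math}.

\bibitem{OA2} OpenAI, \emph{Nuclear dimension and Jiang--Su stability without elementary subquotients}, preprint (September 2026), \texttt{github.com/openai/math}.

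\bibitem{PS} M. Pagliero and G. Szab\'o, \emph{Classification of equivariantly $\mathcal O_2$-stable amenable actions on nuclear C*-algebras}, J. Funct. Anal. \textbf{288} (2025).

\bibitem{Ro1} L. Robert, \emph{On the comparison of positive elements of a C*-algebra by lower semicontinuous traces}, Indiana Univ. Math. J. \textbf{58} (2009), 2509--2515.

\bibitem{Ro2} L. Robert, \emph{Classification of inductive limits of 1-dimensional NCCW complexes}, Adv. Math. \textbf{231} (2012), 2802--2836.

\bibitem{SWW} Y. Sato, S. White, and W. Winter, \emph{Nuclear dimension and $\mathcal Z$-stability}, Invent. Math. \textbf{202} (2015), 893--921.

\bibitem{Sc} C. Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. (2) \textbf{192} (2020), 309--352.

\bibitem{Sz1} G. Szab\'o, \emph{On a categorical framework for classifying C*-dynamics up to cocycle conjugacy}, J. Funct. Anal. \textbf{280} (2021), 108927.

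\bibitem{Sz2} G. Szab\'o, \emph{The classification of Rokhlin flows on C*-algebras}, Comm. Math. Phys. \textbf{382} (2021), 2015--2070.

\bibitem{TWW} A. Tikuisis, S. White, and W. Winter, \emph{Quasidiagonality of nuclear C*-algebras}, Ann. of Math. (2) \textbf{185} (2017), 229--284.

\bibitem{Vo} D. Voiculescu, \emph{A note on quasi-diagonal C*-algebras and homotopy}, Duke Math. J. \textbf{62} (1991), 267--271.

\bibitem{Wi} W. Winter, \emph{Nuclear dimension and $\mathcal Z$-stability of pure C*-algebras}, Invent. Math. \textbf{187} (2012), 259--342.

\bibitem{WZ} W. Winter and J. Zacharias, \emph{The nuclear dimension of C*-algebras}, Adv. Math. \textbf{224} (2010), 461--498.

\end{thebibliography}

\end{document}
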